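\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\z}{\bar z}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A characterization of strong unique continuation for smooth
  elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth determined elliptic system, of any order and in
any dimension, has the strong unique continuation property for all
bounded lower order terms if and only if its principal symbol divides
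the square of a Riemannian metric.  At any point where the determinant
of the symbol is not a power of a quadratic form, up to sign, the
property is destroyed by a smooth, real, symmetric potential which
vanishes to infinite order.
\end{abstract}

\section{Introduction}\label{intro}
{\renewcommand{\thefootnote}{}\footnotetext{MSC 2020: 35B60 (Primary);
35A02, 35J46, 35J48, 35R45 (Secondary)}}

We will determine which smooth elliptic systems have strong unique
continuation regardless of their lower order terms.  Throughout,
$\Omega\subseteq\re^n$ is open, $n\ge2$, and
$P=\sum_{|\alpha|\le m}a_\alpha(x)\partial^\alpha$ has order $m\ge1$
and smooth real $N\times N$ coefficients.  The principal symbol
$p(x,\xi)=\sum_{|\alpha|=m}a_\alpha(x)\xi^\alpha$ is invertible for
real $\xi\ne0$.  Complex equations, whether complex linear or only real
linear, are included by separating real and imaginary parts.  For
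$0\le k<m$, the inequality
\begin{equation}\label{ineq}
  |Pu|\le C\sum_{|\alpha|\le k}|\partial^\alpha u|
\end{equation}
has the \emph{strong unique continuation property} (SUCP) if, for every
$C$, each $H^m_{loc}$ solution on a connected open subset of $\Omega$
which has a zero of infinite order is identically zero.  A zero of
infinite order is a point $x_0$ with
$\int_{|x-x_0|<\rho}|u|^2=O(\rho^M)$ for every $M$.

The main result, Theorem \ref{main}, is that (\ref{ineq}) with $k=m-1$
has the SUCP if and only if there are a Riemannian metric $g(x,\xi)$
and a matrix $b(x,\xi)$, polynomial in $\xi$, such that
\begin{equation}\label{divide}
  b(x,\xi)\,p(x,\xi)=g(x,\xi)^2\,I.
\end{equation}
Nothing is assumed about the multiplicity or the smoothness of the
characteristic roots.  Condition (\ref{divide}) can fail in two ways.
If $|\det p(x_0,\cdot)|$ is not a power of a quadratic form, we find a
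smooth real solution of $Pu=Vu$ with a zero of infinite order at $x_0$,
where $V$ is smooth, real and symmetric.  If $|\det p|$ is a power of a
metric $g$, but $p^{-1}$ has a pole of order at least three along
$g=0$, we find continuous lower order terms for which a solution
vanishes on one side of a hypersurface.  For constant coefficients we
also obtain the answer for every $k$.

The question was suggested by the vector valued Beltrami systems of
Rosay \cite{rosay} and Coffman and Pan \cite{cp}, which fail the SUCP
although they are close to the Cauchy-Riemann system.  Positive results
have been proved for particular classes: planar first order systems
(\cite{carleman}, \cite{okaji}), real second order equations
(\cite{aronszajn}, \cite{h3}), certain fourth order equations
(\cite{ab}, \cite{lb}), powers of the Laplacian (\cite{lin},
\cite{lnw}), and the Dirac and Lam\'e systems (\cite{do}, \cite{am}).
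The closest negative result is Alinhac's theorem \cite{alinhac}.  It
gives a complex potential and a complex solution for a scalar operator
whose symbol has two \emph{simple}, non-conjugate roots on a
two-dimensional plane.  Particular operators with multiple
characteristics that fail weak unique continuation go back to Cohen
\cite{cohen} and Pli\'s \cite{plis}; see also \cite{h1}.  From these
papers we take the ideas of cutting off one solution where another
dominates it, and of making the error flat on the zero set.

Section \ref{setup} collects the constructions and estimates, and
Section \ref{examples} uses them to build the two counterexamples.
Section \ref{char} proves the characterization and applies it to
Beltrami systems.  Some cases that it does not cover are discussed in
Section \ref{remarks}.

\section{General Setup}\label{setup}

\subsection{The symbol}

The polynomial $\det p(x,\cdot)$ has no zero on the connected set
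$\re^n\setminus\{0\}$, so its degree $mN$ is even.  Put
$$g(x,\xi)=|\det p(x,\xi)|^{2/(mN)},$$
and call $x$ a \emph{Riemannian point} if $g(x,\cdot)$ is a quadratic
form.

Suppose every point is Riemannian.  Then $g$ is a smooth metric on
covectors and $\det p=\pm g^{mN/2}$.  By Cramer's rule there is a least
integer $r\ge1$, the \emph{pole order} of $p$, such that $b=g^rp^{-1}$
is a polynomial in $\xi$ for every $x$.  It is homogeneous of degree
$2r-m$ and has smooth coefficients.  By minimality there is a point
$x_0$ where $g$ does not divide $b$.  A definite quadratic form has no
repeated factor, so there are $\zeta\in\co^n\setminus\{0\}$ and
$\ee\in\re^N$ with
\begin{equation}\label{null}
  g(x_0,\zeta)=0,\qquad b(x_0,\zeta)\ee\ne0.
\end{equation}

At a point which is not Riemannian we will use the following geometry.

\begin{lem}\label{ellipses}
  If $0$ is not a Riemannian point, there are
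  $\zeta_1,\ldots,\zeta_n\in\co^n\setminus\{0\}$ with
  $\det p(0,\zeta_j)=0$, and $0<\kappa<1$, such that
  $H(x)=\max_j|\zeta_j\cdot x|$ is a norm on $\re^n$ and each function
  $\zeta_j\cdot x$ omits a closed ray $e^{i\theta_j}[0,\infty)$ on the
  cone
  $$\Gamma_j=\{x:|\zeta_j\cdot x|>\kappa H(x)\}.$$
\end{lem}
\begin{proof}
  A continuous function obeying the parallelogram law is a quadratic
  form.  So there is a real two-dimensional subspace $\Pi$ on which
  $g(0,\cdot)$ is not quadratic.  On $\Pi$, $|\det p(0,\cdot)|$ is a
  product of positive definite quadratic forms, and two of them, $q_1$
  and $q_2$, are not proportional.  Rescale them so that $q_1-q_2$
  takes both signs.  For $j=1,2$ let $\RE\zeta_j$, $\IM\zeta_j$ be a
  $q_j$-orthonormal basis of $\Pi$.  Then $q_j(\zeta_j)=0$, and
  $\RE(e^{-i\theta}\zeta_j)$ traces out the ellipse $\{q_j=1\}$.  Each
  of the two ellipses has a point strictly inside the other.

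  Let $\eta_3,\ldots,\eta_n$ span a complement of $\Pi$, and choose
  $\xi_0\in\Pi$ with $0<q_1(\xi_0)<1$.  For $j\ge3$ put
  $\zeta_j=\xi_0+\lambda_j\eta_j$, where $\lambda_j$ is a root of
  $\det p(0,\xi_0+\lambda\eta_j)$.  It is not real.  If
  $e^{-i\theta_j}\lambda_j$ is imaginary, then
  $\RE(e^{-i\theta_j}\zeta_j)=(\cos\theta_j)\xi_0$ is strictly inside
  the first ellipse.

  Thus there is $\kappa<1$ such that for every $j$ some vector
  $\RE(e^{-i\theta_j}\zeta_j)$ is a multiple, by a factor in
  $[0,\kappa]$, of a point on one of the two ellipses.  If
  $\zeta_j\cdot x\in e^{i\theta_j}[0,\infty)$, it follows that
  $$|\zeta_j\cdot x|=\RE(e^{-i\theta_j}\zeta_j)\cdot x\le
  \kappa\max(|\zeta_1\cdot x|,|\zeta_2\cdot x|),$$
  so $x\notin\Gamma_j$.  The real and imaginary parts of the $\zeta_j$
  span $\re^n$, so $H$ is a norm.
\end{proof}

\subsection{Approximate solutions}

Write $\rho=|x|$.  In this subsection and the next, functions are smooth
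on a small punctured ball, or on its intersection with a cone, and the
ball may be shrunk as needed.  A function is \emph{moderate} if each of
its derivatives is $O(\rho^{-C})$ for some $C$, and \emph{negligible}
if each is $O(\rho^M)$ for all $M$.  A negligible function on the
punctured ball extends smoothly to the origin and vanishes there to
infinite order.

On a slit plane, with a bounded branch of the argument, let
$$F(w)=\exp\big((\log w)^3\big).$$
The next Lemma replaces the usual transport equations, which require
control of the multiplicity, by polynomial algebra.  It allows $P$ to
have complex coefficients.

\begin{lem}\label{wave}
  Suppose $p(0,\zeta)v=0$, with $v\in\co^N$, and let $\Gamma$ be an
  open cone on which $|\zeta\cdot x|\ge c\rho$ and $\zeta\cdot x$ omits
  a ray from $0$.  Then there is a function $U=F(\zeta\cdot x)a(x)$ on
  $\Gamma$ near $0$ such that $PU/F(\zeta\cdot x)$ is negligible and
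  $\partial^\beta(a-v)=O(\rho^{1/2-|\beta|})$ for all $\beta$.
\end{lem}
\begin{proof}
  For $l\ge0$ let $F_l$ be the $l$th derivative of $F$.  For $l<0$
  define $F_l(w)=\int_0^wF_{l+1}$, integrating along the ray.  Since
  $$\log|F(w)|=(\log|w|)^3-3(\arg w)^2\log|w|,$$
  $|F|$ increases along rays near $0$.  So for every integer $l$,
  \begin{equation}\label{Fl}
    F_l'=F_{l+1},\qquad
    |F_l(w)|\le C_l|w|^{-l}\big|\log|w|\big|^{2|l|}|F(w)|.
  \end{equation}
  For a polynomial $q=\sum c_\alpha x^\alpha$ with $c_\alpha\in\co^N$,
  and an integer $\nu$, put
  $$T_\nu q=\sum c_\alpha x^\alpha F_{|\alpha|-\nu}(\zeta\cdot x),$$
  and let $\MM_\nu$ be the range of $T_\nu$.  Then
  $x_j\MM_\nu\subseteq\MM_{\nu+1}$ and
  $\partial_jT_\nu q=T_{\nu-1}(\partial_j+\zeta_j)q$.  Hence
  $P_0=p(0,\partial)$ satisfies
  $$P_0T_\nu q=T_{\nu-m}\,p(0,\partial+\zeta)q.$$
  A nonzero scalar operator with constant coefficients is surjective on
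  polynomials.  Applying this to $\det p(0,\partial+\zeta)$ and using
  the adjugate matrix, we see that $P_0:\MM_\nu\to\MM_{\nu-m}$ is onto.

  Expand the coefficients of $P$ in Taylor series, $P\sim\sum_{j\ge0}P_j$,
  where $P_j$ contains the terms $x^\beta\partial^\alpha$ with
  $|\beta|-|\alpha|=j-m$.  Then $P_j\MM_\nu\subseteq\MM_{\nu+j-m}$.  The
  function $U_0=F(\zeta\cdot x)v\in\MM_0$ satisfies $P_0U_0=0$, and we
  can successively choose $U_\nu\in\MM_\nu$ with
  $$P_0U_\nu=-\sum_{j=1}^\nu P_jU_{\nu-j}.$$
  By (\ref{Fl}), $A_\nu=U_\nu/F(\zeta\cdot x)$ satisfies
  $\partial^\beta A_\nu=O(\rho^{\nu-1/2-|\beta|})$.  Cut off $A_\nu$,
  $\nu\ge1$, outside rapidly shrinking balls and add, as in Borel's
  lemma.  This gives $a$ with
  $\partial^\beta(a-\sum_{\nu<M}A_\nu)=O(\rho^{M-1/2-|\beta|})$ for all
  $M\ge1$ and $\beta$, and the conclusions follow.
\end{proof}

\subsection{Dividing the error by the solution}

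To turn an approximate solution into a solution of $Pu=Vu$ we have to
divide by $u$, which may have many zeros.  We first make the zeros
nondegenerate, using this case of Yomdin's quantitative Sard theorem
\cite{yomdin}: \emph{if a real function $\varphi$ has
$\mathcal{C}^{2n+1}$ norm at most $M$ on the closed unit ball of
$\re^n$, and $0<\gamma<1$, then
$\varphi(\{|\nabla\varphi|\le\gamma\})$ can be covered by
$C(n,M)\gamma^{-1/2}$ intervals of length $\gamma$.}

\begin{lem}\label{sard}
  Let $h_1,\ldots,h_L$ be bounded, moderate, $\re^N$-valued functions on
  a punctured ball, with $\sum|h_l|\ge c>0$.  Then some real linear
  combination $h=\sum c_lh_l$ satisfies $|h|+|\nabla h|\ge\rho^C$ near
  $0$, for some $C$.
\end{lem}
\begin{proof}
  There is a constant $A$ such that, for large $j$, the shell
  $2^{-j-1}\le\rho\le2^{-j}$ is covered by $2^{Aj}$ small balls with
  the following two properties.  After any one of them is magnified to
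  the unit ball, all the $h_l$ are uniformly bounded in
  $\mathcal{C}^{2n+1}$, and some component of some $h_l$ is uniformly
  bounded away from zero.

  Fix a ball and such a component, and fix all coefficients in $[0,1]$
  except the corresponding $c_l$.  That component of $h$, divided by the
  same component of $h_l$, equals $c_l-\varphi$, with $\varphi$
  uniformly bounded in $\mathcal{C}^{2n+1}$.  If
  $|h|+|\nabla h|\le\gamma$ somewhere in the ball, then
  $|c_l-\varphi|+|\nabla\varphi|\le C\gamma$ there.  By Yomdin's theorem
  this confines $c_l$ to a set of measure at most $C\gamma^{1/2}$.

  Take $\gamma=2^{-2(A+1)j}$.  The coefficient vectors in $[0,1]^L$
  excluded by the $j$th shell have measure at most $C2^{-j}$.  By the
  Borel-Cantelli lemma, almost every vector is excluded only finitely
  often.
\end{proof}

\begin{lem}\label{division}
  Let $\widetilde P$ be a real operator with moderate coefficients and
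  principal symbol $p$.  Let $h$ be bounded, moderate and
  $\re^N$-valued, with $|h|+|\nabla h|\ge\rho^C$, and suppose
  $\widetilde Ph$ is negligible.  Then there are a negligible $w$ with
  $|w|\le|h|/2$, and a negligible real symmetric matrix $V$, such that
  $\widetilde P(h+w)=V(h+w)$.
\end{lem}
\begin{proof}
  We may assume $|h|\le1$.  Let $\NN_j$ consist of the functions
  $q(x,h(x))$, where $q(x,\sigma)$ is an $\re^N$-valued homogeneous
  polynomial of degree $j$ in $\sigma\in\re^N$, with negligible
  coefficients.  Note that $\NN_{j+1}\subseteq\NN_j$.  We claim that for
  $f\in\NN_j$ there is $w_j\in\NN_{j+m}$ with
  $\widetilde Pw_j-f\in\NN_{j+1}$.

  Denote the components of $h$ by $h^l$, and consider
  $$D_x=p\Big(x,\sum_l\nabla h^l(x)\frac{\partial}{\partial\sigma_l}\Big)$$
  as a map from homogeneous polynomials of degree $j+m$ to those of
  degree $j$.  Use the inner product in which $\partial/\partial\sigma_l$
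  is adjoint to multiplication by $\sigma_l$.  Then $D_x^*$ is
  multiplication by the transpose of $p(x,\sum\sigma_l\nabla h^l)$,
  which by ellipticity is injective if $\nabla h\ne0$.  Homogeneity and
  compactness give $D_xD_x^*\ge c|\nabla h|^{2m}$, so the matrix
  $$G_x=\big(D_xD_x^*+|h(x)|^2\big)^{-1}$$
  is moderate.  If $f=q(x,h(x))$, let $w_j=(D_x^*G_xq)(x,h(x))$.  By the
  chain rule, $\widetilde Pw_j$ agrees modulo $\NN_{j+1}$ with
  $$(D_xD_x^*G_xq)(x,h(x))=f-|h|^2(G_xq)(x,h(x)).$$
  This proves the claim.  Applying it repeatedly, we get
  $w_j\in\NN_{j+m}$ such that
  $\widetilde P(h+\sum_{j<J}w_j)\in\NN_J$ for all $J$.

  Let $\vartheta\in\mathcal{C}_0^\infty(-1,1)$ equal $1$ near $0$, and
  $\vartheta_j=\vartheta(|h|^2/\epsilon_j^2)$.  For $|\beta|\le j$ and
  any $M$ we have
  $|\partial^\beta(\vartheta_jw_j)|\le C\rho^M|h|^{j+m-|\beta|}$,
  uniformly in $\epsilon_j$.  Since $|h|\le\epsilon_j$ on the support,
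  we can choose $\epsilon_j$ so that
  $$|\partial^\beta(\vartheta_jw_j)|\le2^{-j}\rho^j|h|^{j-|\beta|},
  \qquad|\beta|\le j.$$
  Then $w=\sum\vartheta_jw_j$ is negligible and $|w|\le C\rho|h|$, which
  is at most $|h|/2$ on a smaller ball.  Also
  $$\partial^\beta\Big(w-\sum_{j<J}w_j\Big)=O(\rho^M|h|^{J-|\beta|})$$
  for all $M$ and $J\ge|\beta|$, because $|h|$ is bounded below on the
  support of each $1-\vartheta_j$.

  Put $\tilde h=h+w$ and $f=\widetilde P\tilde h$.  We have shown that
  every derivative of $f$ is $O(\rho^M|h|^M)$ for all $M$.  Where
  $h\ne0$ define
  \begin{equation}\label{V}
    V=\frac{f\tilde h^T+\tilde hf^T}{|\tilde h|^2}
    -\frac{(f\cdot\tilde h)\,\tilde h\tilde h^T}{|\tilde h|^4}.
  \end{equation}
  Since $|\tilde h|\ge|h|/2$, every derivative of $V$ is again
  $O(\rho^M|h|^M)$.  So $V$, extended by zero, is smooth and
  negligible, and $V\tilde h=f$ everywhere.
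\end{proof}

\subsection{Cutoff functions on strips}

The second counterexample uses a scalar function of $z=x_1+iy$ which
passes through the frequencies $\nu^2$ on a sequence of strips.  This
is similar to the use of annuli in \cite{rosay} and \cite{cp}.  Here
$\partial=\partial/\partial z$ and $\db=\partial/\partial\z$.

Fix $1<s<2$.  Let $y_\nu=-\sum_{j\ge\nu}j^{-s}$ and
$S_\nu=\{y_\nu\le y\le y_{\nu+1}\}$.  Let $G_\nu=c_\nu e^{i\nu^2z}$,
with $c_\nu>0$ chosen so that $|G_{\nu+1}|=|G_\nu|$ on $y=y_\nu$.  Take
a smooth nondecreasing function $\chi$, equal to $0$ near $0$ and to
$1$ near $1$, with $\chi(\sigma)=\sigma$ on $[\frac14,\frac34]$.  Put
$\chi_\nu=\chi(\nu^s(y-y_\nu))$, and define
\begin{equation}\label{f}
  f=(1-\chi_\nu)G_\nu+\chi_\nu G_{\nu+1}\ \text{ on }S_\nu,\qquad
  f=0\ \text{ for }y\ge0.
\end{equation}
Let $S_\nu'$ be the middle half of $S_\nu$, where $\chi_\nu$ is affine.

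\begin{lem}\label{strips}
  The function $f$ is smooth for $y>y_1$.  For fixed $j,l\ge0$ and large
  $\nu$:
  \begin{itemize}
  \item[(a)] $|\partial^j\db^lf|\le C\nu^{2j+sl}|G_\nu|$ on $S_\nu$;
  \item[(b)] $|\partial^jf|\ge c\nu^{2j}|G_\nu|$ on
    $S_\nu\setminus S_\nu'$;
  \item[(c)] $\db^2f=0$ and
    $|\partial^{j+1}f|+|\partial^j\db f|\ge c\nu^{2j+s}|G_\nu|$ on
    $S_\nu'$.
  \end{itemize}
\end{lem}
\begin{proof}
  On $S_\nu$ the ratio $q=G_{\nu+1}/G_\nu$ has modulus
  $e^{-(2\nu+1)(y-y_\nu)}$, which tends uniformly to $1$ because $s>1$.
  Since $s<2$, the product rule gives (a), and also
  $$\partial^jf=(i\nu^2)^jG_\nu\big(1-\chi_\nu+\chi_\nu q+o(1)\big).$$
  Outside $S_\nu'$ we have $|1-2\chi_\nu|\ge\frac12$, which gives (b).
  On $S_\nu'$ the function $\db f=\frac i2\nu^s(G_{\nu+1}-G_\nu)$ is
  holomorphic, and
  $$\partial^j\db f=\tfrac i2\nu^s(i\nu^2)^jG_\nu\big(q-1+o(1)\big).$$
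  Now (c) follows from $|1-\chi_\nu+\chi_\nu q|+|q-1|\ge1$.  Finally,
  $\log|G_\nu|\le C-c\nu^{3-s}$ on $S_\nu$, while $|y|$ is comparable to
  $\nu^{1-s}$.  So (a) shows that $f$ is smooth across $y=0$.
\end{proof}

\subsection{A Carleman inequality}

In this subsection $g$ is any smooth metric near a point $x_0$, and
$\Delta_g$ is its Laplacian.  Take geodesic normal coordinates at $x_0$,
magnify them by $1/\delta$, and multiply $\Delta_g$ by $\delta^2$.  All
constants are independent of the small parameter $\delta$ and of a large
parameter $\tau$.

Write $x=e^{-t}\omega$, so $\rho=e^{-t}$, and work on the cylinder
$\re\times S^{n-1}$ with the measure $dt\,d\omega$.  Let $Z$ denote
$\partial_t$ or one of the standard rotation fields, and put
$$\Lambda^2=\tau^2-\partial_t^2-\Delta_{S^{n-1}}=\tau^2-\sum Z^2,\qquad
\|v\|_l=\|\Lambda^lv\|_{L^2}.$$
Thus $\tau\|v\|_l\le\|v\|_{l+1}$.  Let $\DD^j$ be the class of sums of
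products of at most $j$ factors $\tau$ or $Z$, with coefficients that
are uniformly bounded together with all their derivatives.  For
$E\in\DD^j$ and any integer $l$, $\|Ev\|_l\le C\|v\|_{l+j}$.  If the
part of $E$ of order $j$ in the $Z$'s is uniformly elliptic near the
support of $v$, the usual elliptic estimate and interpolation give
\begin{equation}\label{ell}
  \|v\|_j\le C\big(\|Ev\|_0+\tau^j\|v\|_0\big).
\end{equation}

Let $\mu=1/\cosh t$.  Conjugation by a power of $\mu$ preserves $\DD^j$,
and for $t\ge-1$ both $\mu/\rho$ and $\rho/\mu$ are bounded with all
their derivatives.  Choose $\phi(t)$ with $\phi''=\mu$ and
$1\le\phi'\le1+\pi$.  The case $j=0$ of the next Lemma is the classical
estimate with a convexified logarithmic weight (compare
\cite[Section 17.2]{h3}).  We need it in negative norms.

\begin{lem}\label{carl}
  Let $c\in\re$ and let $j\ge0$ be an integer.  For small $\delta$, large
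  $\tau$, and $u\in\mathcal{C}_0^\infty(\{0<\rho<1\})$,
  $$\|\rho^{c+1/2}e^{\tau\phi}u\|_{2-2j}\le
  C\tau^{1/2}\|\rho^{c+2}e^{\tau\phi}\Delta_gu\|_{-2j}.$$
\end{lem}
\begin{proof}
  Let $n_0=(n-2)/2$.  In geodesic polar coordinates, for $t\ge0$,
  $$L:=\rho^{n_0+2}\Delta_g\rho^{-n_0}=\partial_t^2-A(t)+\mu Y_1,\qquad
  A(t)=-\Delta_{S^{n-1}}+n_0^2+\delta\mu Y_2,$$
  where $Y_l\in\DD^l$ and $A(t)$ is a symmetric differential operator on
  the sphere.  Extend $L$ to the whole cylinder by cutting off $Y_1$ and
  $Y_2$ in $-1<t<0$.  Put $\psi=\tau\phi-(c-n_0)t$ and
  $L_\psi=e^\psi Le^{-\psi}$.  For large $\tau$ we have
  $\tau/2\le\psi'\le5\tau$, and $\psi''=\tau\mu$.  With
  $v=\rho^ce^{\tau\phi}u$, it is enough to prove
  \begin{equation}\label{shift}
    \|\mu^{1/2}v\|_{2-2j}\le C\tau^{1/2}\|L_\psi v\|_{-2j}.
  \end{equation}

  First let $j=0$, let $v$ be any test function on the cylinder, and
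  omit the term $\mu Y_1$.  Then $L_\psi$ is the sum of the symmetric
  operator $S=\partial_t^2+(\psi')^2-A$ and the antisymmetric operator
  $K=-2\psi'\partial_t-\psi''$, and
  $$[S,K]=-4\partial_t\psi''\partial_t+4(\psi')^2\psi''-\psi''''
  -2\psi'A'.$$
  Since $A'\in\delta\mu\DD^2$, for large $\tau$ we get
  $$\|L_\psi v\|_0^2\ge\langle[S,K]v,v\rangle\ge
  \tfrac12\tau^3\|\mu^{1/2}v\|_0^2-C\delta\tau^{-1}\|\mu^{1/2}v\|_2^2.$$
  Apply (\ref{ell}) to $\mu^{1/2}v$, with $E=\mu^{1/2}L_\psi\mu^{-1/2}$:
  $$\|\mu^{1/2}v\|_2^2\le C\|L_\psi v\|_0^2+C\tau^4\|\mu^{1/2}v\|_0^2
  \le C\tau\|L_\psi v\|_0^2+C\delta\|\mu^{1/2}v\|_2^2.$$
  For small $\delta$ this is (\ref{shift}).  The omitted term changes
  $\|L_\psi v\|_0$ by at most $C\tau^{-1}\|\mu^{1/2}v\|_2$, which is
  absorbed for large $\tau$.  By density the estimate holds for all
  $v\in H^2$.

  For $j\ge1$ let $\tilde v=\Lambda^{-2j}v$.  Each commutator
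  $[Z,L_\psi]$ is in $\mu\DD^2$, so
  $[L_\psi,\Lambda^{2j}]\in\DD^{2j+1}\mu$.  Therefore
  $$\|L_\psi\tilde v\|_0\le\|L_\psi v\|_{-2j}+C\|\mu\tilde v\|_1
  \le\|L_\psi v\|_{-2j}+C\tau^{-1}\|\mu^{1/2}\tilde v\|_2.$$
  The case $j=0$ now gives
  $\|\mu^{1/2}\tilde v\|_2\le C\tau^{1/2}\|L_\psi v\|_{-2j}$.  Since
  $\mu^{1/2}\Lambda^{2j}\mu^{-1/2}\in\DD^{2j}$, we also have
  $\|\mu^{1/2}v\|_{2-2j}\le C\|\mu^{1/2}\tilde v\|_2$.
\end{proof}

\begin{lem}\label{positive}
  Let $1\le d\le m$.  Suppose there are a smooth metric $g$ on $\Omega$
  and smooth differential operators $B$ of order $4d-m$, and $R$ of order
  at most $3d$, with $BP=\Delta_g^{2d}I+R$.  Then (\ref{ineq}) with
  $k=m-d$ has the SUCP.
\end{lem}
\begin{proof}
  Use the magnified coordinates at a zero $x_0$ of infinite order, and
  multiply $P$, $B$, $R$ by $\delta^m$, $\delta^{4d-m}$, $\delta^{4d}$.
  The coefficients of $P$ and $B$ stay bounded in $\mathcal{C}^\infty$,
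  and those of $R$ become $O(\delta^d)$.  The constant in (\ref{ineq})
  also becomes $O(\delta^d)$.

  For $u\in\mathcal{C}_0^\infty(\{0<\rho<1\})$, apply Lemma \ref{carl}
  with $j=1,\ldots,2d$ in succession.  Each step raises the power of
  $\rho$ by $3/2$, so
  $$\|\rho^de^{\tau\phi}u\|_0\le
  C\tau^d\|\rho^{4d}e^{\tau\phi}(BPu-Ru)\|_{-4d}.$$
  For $t\ge-1$, the operator
  $\rho^{4d}e^{\tau\phi}Be^{-\tau\phi}\rho^{-m}$ is in $\DD^{4d-m}$, and
  $\rho^{4d}e^{\tau\phi}Re^{-\tau\phi}\rho^{-d}$ is in
  $\delta^d\DD^{3d}$.  Hence
  $$\|\rho^de^{\tau\phi}u\|_0\le C\tau^{d-m}\|\rho^me^{\tau\phi}Pu\|_0
  +C\delta^d\|\rho^de^{\tau\phi}u\|_0.$$
  Absorb the last term, and apply (\ref{ell}) with
  $E=\rho^{m+d}e^{\tau\phi}Pe^{-\tau\phi}\rho^{-d}$.  The result is
  $\|\rho^de^{\tau\phi}u\|_m\le C\tau^d\|\rho^me^{\tau\phi}Pu\|_0$, and
  so
  \begin{equation}\label{final}
    \sum_{|\alpha|\le m-d}\|\rho^me^{\tau\phi}\partial^\alpha u\|_0
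    \le C\|\rho^de^{\tau\phi}u\|_{m-d}
    \le C\|\rho^me^{\tau\phi}Pu\|_0.
  \end{equation}

  Now let $u$ solve (\ref{ineq}) and vanish to infinite order at $x_0$.
  Interior elliptic estimates on dyadic shells show that its derivatives
  of order at most $m$ also vanish to infinite order in $L^2$.  As
  $e^{\tau\phi}$ grows only like a power of $1/\rho$, (\ref{final})
  applies to $u$ times a cutoff which equals $1$ for $\rho\le\frac12$.
  For small $\delta$, the part of the right side with $\rho<\frac12$ is
  absorbed, leaving
  $$\|\rho^me^{\tau\phi}u\|_{L^2(\rho<1/2)}\le C_ue^{\tau\phi(\log2)}.$$
  Letting $\tau\to\infty$ gives $u=0$ for $\rho<\frac12$.  The number
  $\delta$ can be chosen locally uniformly in $x_0$, so the interior of
  the zero set of $u$ is nonempty, open and closed.
\end{proof}

\section{Examples}\label{examples}

\begin{example}\label{ex1}
  \emph{Suppose $0$ is not a Riemannian point.  Then, on a ball about
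  $0$, there are a smooth real symmetric matrix $V$ and a smooth real
  solution of $Pu=Vu$, both vanishing to infinite order at $0$, such that
  $u$ does not vanish on any open set.}

  Take $\zeta_j$, $\Gamma_j$ and $H$ from Lemma \ref{ellipses}, and
  nonzero vectors $v_j\in\ker p(0,\zeta_j)$.  Let $U_j$ be the
  approximate solutions on $\Gamma_j$ from Lemma \ref{wave}, and write
  $\Phi_j=F(\zeta_j\cdot x)$.  Choose smooth real functions $\chi_j$ on
  $\re^n\setminus\{0\}$, homogeneous of degree zero and supported in
  $\Gamma_j$, with $\chi_j=1$ near the set where
  $|\zeta_j\cdot x|=H(x)$.  Define
  $$W=\Big(\sum_j\chi_j^2|\Phi_j|^2\Big)^{1/2}>0.$$

  For $x=e^{-t}\omega\in\Gamma_j$ we have
  $$\log|\Phi_j|=-t^3+3t^2\log|\zeta_j\cdot\omega|+O(t),$$
  and so $\log W=-t^3+3t^2\log H(\omega)+O(t)$.  Where $\chi_j\ne1$, the
  ratio $|\zeta_j\cdot\omega|/H(\omega)$ is bounded by a constant less
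  than $1$.  Therefore
  \begin{equation}\label{dominated}
    |\Phi_j|\le e^{-ct^2}W=O(\rho^M)W\quad\text{for every }M,
    \text{ on }\Gamma_j\cap\{\chi_j\ne1\}.
  \end{equation}
  In particular $|\Phi_j|\le W$ on $\Gamma_j$ near $0$.  Since
  $\nabla\log\Phi_j$ is moderate, so are $\nabla\log W$ and
  $\chi_jU_j/W$.  By Lemma \ref{wave} and (\ref{dominated}), both terms
  of
  $$W^{-1}P(\chi_jU_j)=W^{-1}\chi_jPU_j+W^{-1}[P,\chi_j]U_j$$
  are negligible.

  Let $h_1,\ldots,h_{2n}$ be the real and imaginary parts of the
  $\chi_jU_j/W$.  They are bounded and moderate, and
  $\sum|h_l|^2\ge c>0$ near $0$ because $U_j/\Phi_j\to v_j$.  The real
  operator $\widetilde P=W^{-1}PW$ has moderate coefficients and sends
  each $h_l$ to a negligible function.  Choose $h$ by Lemma \ref{sard},
  and then $w$ and $V$ by Lemma \ref{division}.  The function
  $u=W(h+w)$ solves $Pu=Vu$.  Both $u$ and $V$ are negligible, so they
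  are smooth and flat at $0$.  Finally, $u$ has the same zeros as $h$ in
  the punctured ball, and $\nabla h\ne0$ at those zeros.
\end{example}

\begin{example}\label{ex2}
  \emph{Suppose every point is Riemannian and the pole order is
  $r\ge3$.  Then, near some point $x_0$, there are an operator with
  principal symbol $p$ and continuous real coefficients, and a smooth
  real solution whose support is one side of a smooth hypersurface
  through $x_0$.}

  Take $x_0$, $\zeta$ and $\ee$ from (\ref{null}).  We first choose a
  smooth complex function $z$ with $z(x_0)=0$ and $dz(x_0)=\zeta$, such
  that $g(x,dz)$ vanishes to infinite order on $\{\IM z=0\}$.  The
  covectors $\RE\zeta$ and $\IM\zeta$ are independent.  Prescribe
  $z=\RE\zeta\cdot(x-x_0)$ on the hyperplane $\IM\zeta\cdot(x-x_0)=0$.
  The equation $g(x,\RE\zeta+\lambda\IM\zeta)=0$ has a simple root
  $\lambda(x)$ near $i$, so the equation $g(x,dz)=0$ successively
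  determines all the transverse derivatives of $z$ on this hyperplane.
  Borel's lemma gives $z$.  Write $z=x_1+iy$, and complete $(x_1,y)$ to a
  coordinate system.

  Let $f=f(z)$ be the function (\ref{f}) with $s=\frac54$.  Let $B$ be a
  smooth real operator with principal symbol $b=g^rp^{-1}$, and put
  $$u=\RE B(f\ee).$$
  This is smooth and vanishes for $y\ge0$.  Define
  $$f_0=\partial^{2r-1}f,\qquad f_1=\partial^{2r-2}\db f,\qquad
  \Theta=|f_0|+|f_1|.$$
  By Lemma \ref{strips}, $\Theta\ge c\nu^{4r-4+s}|G_\nu|$ on $S_\nu$, and
  $\Theta\ge c\nu^{4r-2}|G_\nu|$ on $S_\nu\setminus S_\nu'$.  By part (a)
  of that Lemma, every $\partial^j\db^lf$ with $j+l\le2r-1$, other than
  $f_0$ and $f_1$, is $o(\Theta)$ as $y\to0^-$.

  The principal symbol of $PB$ is $g^rI$.  By the choice of $z$, the
  terms of order $2r$ in $PB(f\ee)$ are a smooth multiple of
  $\partial^r\db^rf$, and other derivatives of $f$ with coefficients that
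  are flat at $y=0$.  The latter terms are $o(\Theta)$.  The former
  vanishes on $S_\nu'$, and elsewhere it is at most
  $C\nu^{2r+sr}|G_\nu|$.  This is also $o(\Theta)$, because $r\ge3$
  implies $\frac{13}4r<4r-2$.  So there are smooth $\co^N$-valued
  functions $R_0$, $R_1$ with
  \begin{equation}\label{Pu}
    Pu=\RE(f_0R_0+f_1R_1)+o(\Theta).
  \end{equation}

  Next we bound the derivatives of $u$ from below.  Let
  $$T=\big(\partial_{x_1}^{m-1-j}\partial_y^ju\big)_{j=0}^{m-1}
  \in\re^{mN},$$
  and put $v(\lambda)=b(x,dx_1+\lambda\,dy)\ee$ and
  $J(\lambda)=(v,\lambda v,\ldots,\lambda^{m-1}v)$.  Substituting
  $\partial_{x_1}=\partial+\db$ and $\partial_y=i(\partial-\db)$ gives
  \begin{equation}\label{T}
    T=\RE(f_0J_0+f_1J_1)+o(\Theta),
  \end{equation}
  where $J_0=J(i)$ and $J_1=(2r-1)J(i)-2iJ'(i)$.

  We claim that $J_0,J_1,\bar J_0,\bar J_1$ are linearly independent near
  $x_0$.  Write $p(x_0,dx_1+\lambda\,dy)=\sum_{j=0}^mp_j\lambda^j$, and
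  let $\mathcal{A}$ be the real companion matrix
  $$\mathcal{A}(v_0,\ldots,v_{m-1})=
  \Big(v_1,\ldots,v_{m-1},-p_m^{-1}\sum_{j<m}p_jv_j\Big).$$
  Since $pb=g^rI$, at $x_0$ we have
  $(\mathcal{A}-\lambda)J(\lambda)=O((\lambda-i)^r)$.  Thus
  $(\mathcal{A}-i)J(i)=0$ and $(\mathcal{A}-i)J'(i)=J(i)$, and
  $J(i)\ne0$ by (\ref{null}).  So $J_0$ and $J_1$ are independent vectors
  in the generalized eigenspace for $i$.  Their conjugates lie in the one
  for $-i$, and the claim follows.

  Consequently $|T|\ge c\Theta>0$ for small $y<0$, and there is a smooth
  real matrix $K(x)$ with $KJ_0=R_0$ and $KJ_1=R_1$.  By (\ref{Pu}) and
  (\ref{T}), $Pu-KT=o(|T|)$.  Therefore the matrix
  $$K_1=\frac{(Pu-KT)\,T^T}{|T|^2}\quad(y<0),\qquad K_1=0\quad(y\ge0)$$
  is continuous.  The required equation is $Pu=(K+K_1)T$, and the support
  of $u$ near $x_0$ is $\{y\le0\}$.
\end{example}

\section{The characterization}\label{char}

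\begin{thm}\label{main}
  For a smooth elliptic system $P$ of order $m$ on $\Omega$, with
  principal symbol $p$, the following are equivalent.
  \begin{itemize}
  \item[(i)] The inequality (\ref{ineq}) with $k=m-1$ has the SUCP.
  \item[(ii)] Every linear system with principal symbol $p$ and
    continuous coefficients, on any open subset of $\Omega$, has the SUCP.
  \item[(iii)] Every point is Riemannian, and the pole order of $p$ is at
    most $2$.
  \item[(iv)] There are a smooth Riemannian metric $\tilde g$ and a
    matrix $\tilde b$, polynomial in $\xi$, with
    $\tilde bp=\tilde g^2I$.
  \end{itemize}
  At each point which is not Riemannian, the SUCP fails for $Pu=Vu$ with
  some smooth real symmetric $V$ that is flat at the point.  If every
  point is Riemannian and the pole order is at least $3$, then even weak
  unique continuation fails for one of the systems in (ii).
\end{thm}
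\begin{proof}
  The last two assertions are Examples \ref{ex1} and \ref{ex2}, and
  together they show that (ii) implies (iii).  If (iii) holds, let $B$ be
  a smooth operator with principal symbol $g^2p^{-1}$.  Then
  $BP-\Delta_g^2I$ has order at most $3$, and Lemma \ref{positive} with
  $d=1$ gives (i).  Continuous coefficients are locally bounded, so (i)
  implies (ii).

  Clearly (iii) implies (iv).  Conversely, (iv) shows that
  $\det p(x,\cdot)$ divides $\tilde g(x,\cdot)^{2N}$.  A definite
  quadratic form is irreducible over $\re$, so $\det p(x,\cdot)$ is a
  multiple of $\tilde g(x,\cdot)^{mN/2}$.  Hence $g$ is a positive
  function times $\tilde g$, and (iii) follows.
\end{proof}

Comparing degrees in (iv) shows that no elliptic system of order $m\ge5$
satisfies (i).  The only real scalar symbols that satisfy it are $\pm g$
and $\pm g^2$.  Operators of Dirac type have pole order $1$, and the
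isotropic Lam\'e system has pole order at most $2$.

When $k<m-1$, the inequality (\ref{ineq}) depends on more than the
principal symbol of $P$.  For homogeneous operators with constant
coefficients the same Lemmas still give a complete answer.  We state it
for complex systems.  A complex symbol and its real form have the same
function $g$ and the same pole order.

\begin{thm}\label{constant}
  Let $P=p(\partial)$ be a homogeneous elliptic system with constant
  complex coefficients, acting on $\co^N$-valued functions, and let
  $0\le k<m$.  Then (\ref{ineq}) has the SUCP if and only if $g$ is a
  quadratic form and the pole order satisfies $r\le2(m-k)$.
\end{thm}
\begin{proof}
  Put $d=m-k$.  If $g$ is not quadratic, apply Example \ref{ex1} to the
  real form of $P$.  If $r\le2d$, apply Lemma \ref{positive} to the real
  form, with $B=(g^{2d}p^{-1})(\partial)$ and $R=0$.

  Suppose $r>2d$.  Choose $\zeta$ and $\ee$ as in (\ref{null}), for the
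  complex matrix $b=g^rp^{-1}$.  Let $z=\zeta\cdot x$, and take $f$ from
  (\ref{f}) with $s=2-2d/r\in(1,2)$.  Let $u=b(\partial_x)(f\ee)$.  Then
  $Pu$ is a constant multiple of $(\partial^r\db^rf)\ee$, so it vanishes
  on $S_\nu'$.  On $S_\nu\setminus S_\nu'$, Lemma \ref{strips} gives
  $$|Pu|\le C\nu^{2r+sr}|G_\nu|=C\nu^{4r-2d}|G_\nu|,$$
  and
  $$\partial_z^ku=(\partial^{2r-d}f)\,b(\zeta)\ee
  +o(\nu^{4r-2d}|G_\nu|),\qquad
  |\partial_z^ku|\ge c\nu^{4r-2d}|G_\nu|.$$
  So $u$ solves (\ref{ineq}) near $\{y=0\}$ and vanishes for $y\ge0$, but
  it is not identically zero.
\end{proof}

For $P=\Delta^\ell$ the condition is $k\le3\ell/2$.  This is the range
found by Protter \cite{protter} for weak unique continuation and by Lin
\cite{lin} for the SUCP, and the Proof shows that it cannot be enlarged
for either property.

We now return to the systems considered in \cite{cp}.

\begin{cor}\label{beltrami}
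  Let $Q(z)$ be a smooth complex $N\times N$ matrix on a plane domain,
  with eigenvalues in the open unit disk.
  \begin{itemize}
  \item The inequality $|u_{\z}-Qu_z|\le C|u|$ has the SUCP if and only
    if $\big(Q-\frac1N(\operatorname{tr}Q)I\big)^2\equiv0$.  In $\co^2$
    this says that $(\operatorname{tr}Q)^2\equiv4\det Q$.
  \item If $Q(0)$ has two different eigenvalues, there is a smooth matrix
    $\widetilde Q$ near $0$, with the same Taylor series at $0$ as $Q$,
    such that $u_{\z}=\widetilde Qu_z$ has a smooth solution with an
    isolated zero of infinite order at $0$.
  \end{itemize}
\end{cor}
\begin{proof}
  With $\sigma=\xi_1+i\xi_2$, the symbol is
  $\frac12(\sigma I-\bar\sigma Q)$.  So $g^N$ is a constant times
  $\prod|\sigma-\lambda_j\bar\sigma|^2$, where the $\lambda_j$ are the
  eigenvalues.  Different points of the unit disk give quadratic factors
  that are not proportional.  Thus a point is Riemannian exactly when $Q$
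  has a single eigenvalue $\lambda$ there.  In that case
  $$(\sigma I-\bar\sigma Q)^{-1}=\sum_{j\ge0}
  \frac{\bar\sigma^j(Q-\lambda I)^j}{(\sigma-\lambda\bar\sigma)^{j+1}},$$
  so the pole order is the index of nilpotency of $Q-\lambda I$.  The
  first statement follows from Theorem \ref{main}.

  For the second, let $v_1$, $v_2$ be eigenvectors of $Q(0)$ for
  $\lambda_1\ne\lambda_2$.  In the Proof of Lemma \ref{ellipses} we can
  take $\zeta_j\cdot x=c_j(z+\lambda_j\z)$, with suitable $c_j>0$.  Apply
  Lemma \ref{wave} to the complex operator
  $P=\partial_{\z}-Q\partial_z$, and let $u=\chi_1U_1+\chi_2U_2$, in the
  notation of Example \ref{ex1}.  As there, $Pu/W$ is negligible and
  $u_z/W$ is moderate.  Moreover,
  $$u_z=\sum_{j=1}^2\chi_j\Phi_j
  \frac{3c_j(\log(\zeta_j\cdot x))^2}{\zeta_j\cdot x}\big(v_j+o(1)\big)
  +o(W).$$
  Since $v_1$ and $v_2$ are independent, $|u|\ge cW$ and $|u_z|\ge cW$
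  near $0$.  So $\widetilde Q=Q+(Pu)\,u_z^*/|u_z|^2$ has the stated
  properties.
\end{proof}

\section{Remarks and Questions}\label{remarks}

\begin{rem}
  The potential in Example \ref{ex1} is real and symmetric, so $P-V$ is
  formally self-adjoint whenever $P$ is.  This applies to
  $\partial_1^4+\partial_2^4$, and to plane anisotropic elasticity with
  simple characteristics.  For the latter, \cite{kns} proves the SUCP when
  all coefficients are in a suitable Gevrey class.  Example \ref{ex1}
  shows that this hypothesis can never be weakened to smoothness of the
  lower order terms.  If $P$ comes from a complex linear system, one can
  instead make $V$ complex linear, by replacing (\ref{V}) with
  $f\tilde h^*/|\tilde h|^2$.
\end{rem}

\begin{rem}
  The lower order terms in Example \ref{ex2} are continuous, and they
  cannot always be made smooth.  Watanabe \cite{watanabe} proved weak
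  unique continuation for scalar operators with constant triple
  characteristics and sufficiently regular coefficients.  Which symbols
  have the SUCP for all \emph{smooth} lower order terms?  By Theorem
  \ref{main}, only Riemannian symbols of pole order at least $3$ remain to
  be decided.
\end{rem}

\begin{rem}
  Theorem \ref{main} concerns the SUCP at all points of $\Omega$.  It does
  not decide what happens at a single Riemannian point which is a limit of
  points that are not Riemannian.  In particular, it does not settle the
  question of \cite{cp} about a smooth matrix $Q$ which is flat at the zero
  of $u$.
\end{rem}

\begin{rem}
  Lemma \ref{positive} and its Proof remain valid for overdetermined
  systems with injective symbol, such as the Cauchy-Riemann equations in
  $\co^n$.  We do not know a necessary and sufficient condition for those
  systems.  The characteristic variety can then have higher codimension,
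  and the two-dimensional sections used in Lemma \ref{ellipses} need not
  meet it.
\end{rem}

\end{document}
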